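# Optimal Estimation of Average Long-Run Effects in Short $T$ Heterogeneous Panels

Claude

*Autonomous unpublished manuscript*

## Abstract

The mean group estimator was introduced to estimate average long-run effects in dynamic heterogeneous panels, but it and its bias-corrected versions require the time dimension, $T$, to grow. This paper finds the best attainable rate of convergence when $T$ is fixed. All coefficients are unit-specific and may depend arbitrarily on the regressors and the initial values. The errors are Gaussian with a common unknown variance. Suppose the autoregressive coefficients are bounded in absolute value by $\bar\rho<1$, there are $k$ other coefficients, and $T\ge 2k+2$. The minimax rate is then $n^{-(1-h_T)/2+o(1)}$, where $h_T\in[0,1)$ is a harmonic measure that depends only on $T$ and $\bar\rho$. It equals zero exactly when $T$ reaches an explicit threshold, asymptotic to $\pi/[4(1-\bar\rho)]$. The exact $\sqrt n$ rate has a second threshold, which is $k\pi/(1-\bar\rho)$ to within $k\pi/2$ periods for richly distributed regressors. Above it, and for $T\geq 2k+7$, a closed-form unbiased estimator of each unit's long-run effect yields an asymptotically normal mean group estimator. If the error variances are unit-specific, no fixed $T$ gives the $\sqrt n$ rate.

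## 1 Introduction

Pesaran and Smith (1995) proposed the mean group (MG) estimator for the average long-run effect, $E[\beta_i/(1-\rho_i)]$, in panels where both the slope, $\beta_i$, and the autoregressive coefficient, $\rho_i$, differ across units. The short $T$ theory of such averages has been developed mainly for static models (Chamberlain, 1992; Graham and Powell, 2012; Sasaki and Ura, 2026). There the individual least squares estimates are unbiased, and the only obstacle is their variance. Pesaran and Yang (2023) relate this obstacle to a tail index and propose a trimmed MG estimator. With a lagged dependent variable the individual estimates are also biased, and the long-run effect is a ratio of them. The remedies of Pesaran and Zhao (1999) and Hsiao et al. (1999) require $T$ to be large.

For fixed $T$, Chamberlain (2022) and Lee (2026) show that conditional mean restrictions on the errors do not in general identify even the mean coefficients. Some further assumption is therefore needed. Arellano and Bonhomme (2012) and Liu et al. (2020) keep $\rho_i$ homogeneous. Mavroeidis et al. (2015) use Gaussian errors and a completeness condition. Pesaran and Yang (2024) estimate finitely many moments of $\rho_i$ in a model without regressors, under stationarity of the first differences. Tang and Yu (2026) identify the distribution of the coefficients when these are independent of the regressors given the initial value. To our knowledge, no rate of convergence is available for the average long-run effect under correlated heterogeneity with $T$ fixed.

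This paper obtains three results for Gaussian errors. First, it determines the minimax exponent for every $T\ge 2k+2$ and every $\bar\rho<1$. The only condition on the regressors, apart from boundedness, is the inverse moment condition used for the static MG estimator. For example, with $\bar\rho=0.9$ and at most two regressors, nine periods give the rate $n^{-1/2+o(1)}$ and eight do not. Second, it constructs an exactly unbiased estimator of an individual long-run effect and shows that averaging it gives $\sqrt n$ inference once $T$ exceeds about $k\pi/(1-\bar\rho)$. This number of periods cannot be reduced by more than $k\pi$. Third, it shows that unit-specific error variances cost a power of $n$ for every fixed $T$.

Several of the tools are borrowed. The duality between linear estimators and two-point lower bounds is due to Donoho and Liu (1991) and Polyanskiy and Wu (2019). Complex analysis was used to evaluate such problems by Moitra and Saks (2013) and Polyanskiy et al. (2017). The Mills ratio estimator of a reciprocal normal mean comes from Voinov and Nikulin (1993) and Andrews and Armstrong (2017). We also use the transformation of Bewley (1979), the identity of Stein (1981), and moment conditions of the functional differencing type (Bonhomme, 2012). The main new steps are the removal of the heterogeneous intercepts and slopes at a subpolynomial cost (Lemma A.4) and the finite variance construction of Section 4.

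Section 2 sets out the model. Section 3 derives the optimal rate, and Section 4 treats $\sqrt n$ estimation. Section 5 considers unit-specific variances, and Section 6 concludes. Proofs are in the mathematical appendix.

**Notations:** $C$ and $c$ are positive constants that may change from line to line. We write $|\cdot|$ for the Euclidean norm of a vector and the total variation of a signed measure, $\|\cdot\|$ for the spectral or Hilbert space norm, and $s_{\min}$ for the smallest singular value. A prime is a transpose without conjugation. For a matrix $W$ of full column rank, $W^+=(W'W)^{-1}W'$. The vector of ones is $\iota$, the last coordinate vector is $e_T$, and $\Phi$ is the standard normal distribution function. Divergences are taken with respect to $y$.

## 2 Heterogeneous dynamic panel data models

Consider
$$y_{it}=\alpha_i+\rho_i y_{i,t-1}+\beta_i'x_{it}+u_{it},\qquad i=1,\dots,n,\quad t=1,\dots,T, \tag{2.1}$$
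where $y_{i0}$ is observed and $x_{it}$ has $k-1\geq 0$ elements. Let $L$ be the $T\times T$ lag matrix, with ones on the first subdiagonal. Put
$$A_z=I-zL,\qquad D=A_1,\qquad H=L+L'.$$
Stack $y_{it}-y_{i0}$ in $y_i$, and let $W_i=(\iota,X_i)$ and $\gamma_i=(\alpha_i-(1-\rho_i)y_{i0},\,\beta_i')'$. Then (2.1) reads
$$A_{\rho_i}y_i=W_i\gamma_i+u_i .$$
For a given unit vector $w$, the parameter of interest is
$$\theta_0=E[g(\rho_i,\gamma_i)],\qquad g(\rho,\gamma)=\frac{w'\gamma}{1-\rho}.$$
When $w$ selects a slope, $\theta_0$ is the average long-run effect of that regressor. We maintain $T\ge 2k+2$ throughout.

**Assumption 1 (errors).** Units are independent and identically distributed. The vector $u_i\sim N(0,\sigma^2I)$ is independent of $(y_{i0},W_i,\rho_i,\gamma_i)$. The precision $\tau=\sigma^{-2}$ is unknown and lies in $[\tau_1,\tau_2]$, with $0<\tau_1<\tau_2$.

**Assumption 2 (random coefficients).** $(\rho_i,\gamma_i)$ lies in $\Theta=J\times\{|\gamma|\le B\}$, where $J=[-\bar\rho,\bar\rho]$ and $0<\bar\rho<1$.

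**Assumption 3 (regressors).** $\|W_i\|$ is bounded and $E\|W_i^+\|^2<\infty$.

**Remark 1.** The distribution of $(\rho_i,\gamma_i)$ given $(W_i,y_{i0})$ is unrestricted on $\Theta$. No stationarity is imposed. The fixed effects and initial values may be unbounded, provided the initial disequilibrium, $\alpha_i-(1-\rho_i)y_{i0}$, is bounded. Assumption 3 allows lags of the regressors and observed common factors.

Fix the law, $\Pi$, of $W_i$, and let $\mathcal P$ be the set of all models that satisfy these assumptions. The minimax root mean squared error is
$$R_n=\inf_{\hat\theta}\sup_{\mathcal P}\big[E(\hat\theta-\theta_0)^2\big]^{1/2}.$$
The estimators below do not use $\Pi$. They may use the bounds in Assumptions 1 and 2.

We drop the index $i$ when discussing one unit, and write $\kappa=1-\rho$ and $\bar\kappa=1-\bar\rho$. Two identities are used repeatedly. The first is algebraic:
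$$(A_\rho v)'A_\rho y=\rho(Dv)'Dy+\kappa^2(Lv)'Ly+\kappa v_Ty_T. \tag{2.2}$$
The second is Gaussian integration by parts. Given $(\rho,\gamma,W)$, a sufficiently integrable vector field $f(y)$ satisfies
$$E[\operatorname{div}f]=\tau E[(A_\rho f)'u],\qquad u=A_\rho y-W\gamma. \tag{2.3}$$

## 3 The optimal rate of convergence

### 3.1 Why does the unit root matter in a stable panel?

For complex $z$ and $v\in\mathbb R^T$, let $Q_z(v)=v'A_z'A_zv$ and $m(v)=\min_{\rho\in J}Q_\rho(v)$. Define
$$\Omega=\{z\in\mathbb C:\ 2\operatorname{Re}Q_z(v)>m(v)\ \text{ for all } v\ne0\}.$$
The expectation of a statistic with bounded variance over $\Theta$ extends holomorphically in $\rho$ to $\Omega$. The long-run effect has a pole at $\rho=1$. The position of this pole relative to $\Omega$ determines the rate. Put
$$\lambda=2\arcsin\frac{1-\bar\rho}{2\sqrt{2-\bar\rho}},\qquad T_0=\frac1\lambda\arccos\frac{1+\bar\rho}{\sqrt8}. \tag{3.1}$$

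**Proposition 1.** *(a) $\Omega$ is a bounded, simply connected domain containing $J$. There is a unique continuous function $h$ on $\overline\Omega$ that is harmonic on $\Omega\setminus J$, equals one on $J$, and vanishes on $\partial\Omega$. (b) $1\in\Omega$ if and only if $T<T_0$.*

For a proof, see sub-section A.2.1.

Set $h_T=h(1)\in(0,1)$ if $T<T_0$, and $h_T=0$ otherwise. Equivalently, $h_T$ is the probability that planar Brownian motion started at $1$ reaches $J$ before it leaves $\Omega$.

### 3.2 Estimation of the error variance

Let $\mathcal B$ be a $2k$-dimensional subspace, chosen measurably in $W$, that contains the columns of $W$ and $L'W$. Let $P$ project onto $\mathcal B^\perp$. Since $e_T=\iota-L'\iota\in\mathcal B$, we have $PL'L=P$. Define
$$Z=(Py,\,PHy),\qquad \Gamma=\det(Z'Z),\qquad (f_1,f_2)=Z\operatorname{adj}(Z'Z),$$
$$\pi_0=\Gamma^3,\qquad \pi_1=\operatorname{div}(\Gamma^2f_1),\qquad \pi_2=\operatorname{div}\!\big[\Gamma^{-1}\operatorname{div}(\Gamma^2f_2)\,f_2\big].$$
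The $\pi_j$ are polynomials in $y$. Denote their population means by $\mu_j$ and their sample means by $\bar\pi_j$. Let $\hat\tau$ be the larger root of $\bar\pi_0t^2-\bar\pi_1t+\bar\pi_2=0$, truncated to $[\tau_1/2,2\tau_2]$. If there is no real root, set $\hat\tau=\tau_1$.

**Proposition 2.** *Under Assumptions 1–3, uniformly over $\mathcal P$, $E|\hat\tau-\tau|^r=O(n^{-r/2})$ for every $r\geq 1$, and*
$$\hat\tau-\tau=\frac1n\sum_{i=1}^n\varsigma_i+O_p(n^{-1}),\qquad \varsigma_i=-\frac{\pi_{0i}\tau^2-\pi_{1i}\tau+\pi_{2i}}{2\mu_0\tau-\mu_1},$$
*where $E(\varsigma_i\mid\rho_i,\gamma_i,W_i)=0$.*

For a proof, see sub-section A.2.2.

### 3.3 A regularized mean group estimator

For a design $W$ and precision $t$, let $\varphi_{W,t}$ minimize
$$\sup_{(\rho,\gamma)\in\Theta}\big[E_{\rho,\gamma,t}\,\varphi(y)-g(\rho,\gamma)\big]^2+\frac1n\int\varphi(y)^2e^{-t\,m(y)/2}\,dy \tag{3.2}$$
over functions that vanish for $|y|>(\log n)^{2/3}$. The problem is strongly convex. Its solution is therefore unique and continuous in $(W,t)$ in the $L^2$ norm, and it has a jointly measurable version.

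Compute $\hat\tau$ from one half of the units. Let $\hat\theta_{RMG}$ be the average of $\varphi_{W_i,\hat\tau}(y_i)$ over the other half, truncated to $[-B/\bar\kappa,B/\bar\kappa]$.

**Theorem 1 (minimax rate).** *Under Assumptions 1–3, for every fixed $T\ge2k+2$,*
$$R_n=n^{-(1-h_T)/2+o(1)},$$
*and $\hat\theta_{RMG}$ attains this rate uniformly over $\mathcal P$. In particular, $R_n=n^{-1/2+o(1)}$ if and only if $T\ge T_0$.*

For a proof, see sub-section A.2.3.

**Remark 2.** The average long-run effect is thus point identified from $2k+2$ periods, however close $\bar\rho$ is to one. The exponent does not depend on $k$, $B$, $\sigma$ or $\Pi$. The lower bound holds even if $\sigma$ is known and the coefficients are independent of the regressors. Correlated heterogeneity therefore has no cost in the exponent.

## 4 Estimation at the $\sqrt n$ rate

### 4.1 An unbiased estimator of an individual long-run effect

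Let $d(W)=s_{\min}(W,L'W)$ and
$$\omega(W)=\max\{|v|^2:\ W'Dv=0,\ |Dv|=1\},\qquad q(W)=\bar\rho+(1-\bar\rho)^2\omega(W).$$
Let $v$ be a maximizer, chosen measurably in $W$. Note that $v_T=\iota'Dv=0$. Fix a smooth function $\chi:\mathbb R\to[0,1]$ that equals one on $(-\infty,-1]$ and zero on $[1,\infty)$. Define
$$\xi=(Dv)'Dy,\qquad \eta=v'y-\omega\xi,\qquad a_0=w'W^+Dy,\qquad a_1=w'W^+Ly,$$
$$\psi=a_0\,\sigma\,\frac{\Phi(\xi/\sigma)-\chi(\eta)}{\Phi'(\xi/\sigma)}.$$
Let $f(y)$ be the solution of smallest norm to the $2k+2$ linear equations
$$W'f=W'Lv,\qquad W'Lf=0,\qquad (Ly)'Lf=0,\qquad y'Hf=v'y. \tag{4.1}$$
The individual estimator is
$$\hat\theta_i(\tau)=a_1+\operatorname{div}(\psi f)+\tau\psi\,[(v-f)'y-\xi]. \tag{4.2}$$

Here $a_1$ is a static regression coefficient, and the remaining terms estimate $E(a_0)/(1-\rho)$. Apart from its factor $a_0$, the function $\psi$ is a Mills ratio in $\xi$, which grows quickly in one tail. The function $\chi(\eta)$ places that tail on the side where $\xi$ is unlikely to be large. The same side works for every $\rho$.

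**Theorem 2 (unbiasedness and moments).** *Suppose Assumptions 1–3 hold, $T\ge2k+7$, $d(W)>0$ and $q(W)\ge q_0>1$. Then for every $(\rho,\gamma)\in\Theta$,*
$$E[\hat\theta_i(\tau)\mid\rho,\gamma,W]=\frac{w'\gamma}{1-\rho}.$$
*Moreover, $E[|\hat\theta_i(\tau)|^p\mid\rho,\gamma,W]\le C\,d(W)^{-2p}$ for $1\le p<\min(q_0,5/2)$.*

For a proof, see sub-section A.2.4.

The index $q$ plays the role that the tail index plays in Pesaran and Yang (2023). Here it is a known function of the design and of $\bar\rho$.

### 4.2 Asymptotic distribution of the mean group estimator

Let $\hat\theta_{MG}=n^{-1}\sum_i\hat\theta_i(\hat\tau)$, with $\hat\tau$ computed from the full sample. Let $\hat\Delta=n^{-1}\sum_i\partial_\tau\hat\theta_i(\hat\tau)$, and let $\hat\varsigma_i$ be $\varsigma_i$ with $(\tau,\mu_0,\mu_1)$ replaced by $(\hat\tau,\bar\pi_0,\bar\pi_1)$. Let $\hat s^2$ be the sample variance of $\hat\theta_i(\hat\tau)+\hat\Delta\hat\varsigma_i$.

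**Theorem 3 (asymptotic normality).** *Suppose Assumptions 1–3 hold, $T\ge2k+7$, $E[d(W_i)^{-5}]<\infty$, and $q(W_i)\ge q_0>2$ almost surely. Then, uniformly over $\mathcal P$,*
$$\sqrt n\,(\hat\theta_{MG}-\theta_0)/\hat s\to_d N(0,1).$$
*In addition, $cn^{-1/2}\le R_n\le Cn^{-1/2}$.*

For a proof, see sub-section A.2.5.

### 4.3 How many periods are needed?

The condition $q>2$ is close to necessary for any estimator.

**Theorem 4 (failure of the $\sqrt n$ rate).** *Suppose Assumptions 1–3 hold and $q(W_i)<(1+\bar\rho)^2/2$ with positive probability. Then $\sqrt n\,R_n\to\infty$, even if $\sigma$ is known.*

**Corollary 1.** *Suppose Assumptions 1–3 hold.*

*(a) Let $X_i$ have a bounded density, or let $k=1$. The conclusions of Theorem 3 hold if $T\ge2k+7$ and $T>k\pi/\lambda$. The last inequality holds whenever*
$$T>k\pi\Big(\frac1{1-\bar\rho}+\frac12\Big).$$

*(b) Let the support of $X_i$ contain a neighbourhood of zero, or let $k=1$. Then $\sqrt n\,R_n\to\infty$ if*
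$$T\le k\pi\Big(\frac1{1-\bar\rho}-\frac12\Big).$$

For proofs, see sub-sections A.2.6 and A.2.7.

There are therefore three regimes. Below $T_0$ the optimal rate is slower than $\sqrt n$ by a power of $n$. Between $T_0$ and the bound in part (b), it is slower by a factor that diverges but is smaller than every power of $n$. Above $k\pi/\lambda$ it is exactly $\sqrt n$. Table 1 gives the thresholds for one regressor.

**Table 1: Thresholds for $T$ when $k=2$ (with $T\geq 6$ maintained)**

| $\bar\rho$ | 0.5 | 0.8 | 0.9 | 0.95 |
|---|---|---|---|---|
| Exponent $1/2$ is attained from $T_0$ | 2.5 | 4.8 | 8.7 | 16.6 |
| The $\sqrt n$ rate is impossible up to | 9.4 | 28.3 | 59.7 | 122.5 |
| The $\sqrt n$ rate is attained above | 15.3 | 34.4 | 65.9 | 128.8 |

## 5 Panels with unit-specific error variances

In static panels, error heteroskedasticity does not affect the rate of the MG estimator. For long-run effects it does.

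**Theorem 5.** *Replace the common precision in Assumption 1 by an unobserved $\tau_i\in[\tau_1,\tau_2]$ with unrestricted distribution, so that $u_i\sim N(0,\tau_i^{-1}I)$ given the unit's parameters, regressors and initial value. Under Assumptions 2 and 3, for every fixed $T$ there is a $\delta>0$ such that $R_n\ge cn^{-1/2+\delta}$.*

For a proof, see sub-section A.2.8.

## 6 Conclusions

Average long-run effects can be estimated from a fixed number of periods when every coefficient is heterogeneous and correlated with the regressors and initial values. Under Gaussian errors with a common variance, the optimal exponent is determined by a harmonic measure. It equals $1/2$ once the panel spans about $\pi/4$ times the longest adjustment time, $1/(1-\bar\rho)$. Conventional $\sqrt n$ inference requires about $k\pi$ such adjustment times.

The results are asymptotic. The $o(1)$ term in Theorem 1 may vanish slowly, and no small sample evidence is offered. The exact $\sqrt n$ threshold is left open within the window of Corollary 1. The optimal exponent under unit-specific variances also remains open, as do models with non-Gaussian errors, unobserved time effects, or more than one lag of the outcome.

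## References

Andrews, I. and T. B. Armstrong (2017). Unbiased instrumental variables estimation under known first-stage sign. *Quantitative Economics* 8, 479–503.

Arellano, M. and S. Bonhomme (2012). Identifying distributional characteristics in random coefficients panel data models. *Review of Economic Studies* 79, 987–1020.

Bewley, R. A. (1979). The direct estimation of the equilibrium response in a linear dynamic model. *Economics Letters* 3, 357–361.

Bonhomme, S. (2012). Functional differencing. *Econometrica* 80, 1337–1385.

Chamberlain, G. (1992). Efficiency bounds for semiparametric regression. *Econometrica* 60, 567–596.

Chamberlain, G. (2022). Feedback in panel data models. *Journal of Econometrics* 226, 4–20.

Donoho, D. L. and R. C. Liu (1991). Geometrizing rates of convergence, II. *Annals of Statistics* 19, 633–667.

Graham, B. S. and J. L. Powell (2012). Identification and estimation of average partial effects in "irregular" correlated random coefficient panel data models. *Econometrica* 80, 2105–2152.

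Hsiao, C., M. H. Pesaran and A. K. Tahmiscioglu (1999). Bayes estimation of short-run coefficients in dynamic panel data models. In *Analysis of Panels and Limited Dependent Variable Models*. Cambridge University Press.

Lee, W. (2026). Identification and estimation of dynamic random coefficient models. *Review of Economic Studies*; arXiv:2505.01600.

Liu, L., H. R. Moon and F. Schorfheide (2020). Forecasting with dynamic panel data models. *Econometrica* 88, 171–201.

Mavroeidis, S., Y. Sasaki and I. Welch (2015). Estimation of heterogeneous autoregressive parameters with short panel data. *Journal of Econometrics* 188, 219–235.

Moitra, A. and M. Saks (2013). A polynomial time algorithm for lossy population recovery. arXiv:1302.1515.

Pesaran, M. H. and R. Smith (1995). Estimating long-run relationships from dynamic heterogeneous panels. *Journal of Econometrics* 68, 79–113.

Pesaran, M. H. and L. Yang (2023). Estimation of average effects in short $T$ heterogeneous panels. arXiv:2310.11680.

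Pesaran, M. H. and L. Yang (2024). Heterogeneous autoregressions in short $T$ panel data models. *Journal of Applied Econometrics* 39; arXiv:2306.05299.

Pesaran, M. H. and Z. Zhao (1999). Bias reduction in estimating long-run relationships from dynamic heterogeneous panels. In *Analysis of Panels and Limited Dependent Variable Models*. Cambridge University Press.

Polyanskiy, Y., A. T. Suresh and Y. Wu (2017). Sample complexity of population recovery. arXiv:1702.05574.

Polyanskiy, Y. and Y. Wu (2019). Dualizing Le Cam's method for functional estimation, with applications to estimating the unseens. arXiv:1902.05616.

Ransford, T. (1995). *Potential Theory in the Complex Plane*. Cambridge University Press.

Rivlin, T. J. (1990). *Chebyshev Polynomials*, 2nd ed. Wiley.

Sasaki, Y. and T. Ura (2026). Slow movers in panel data. arXiv:2110.12041.

Stein, C. (1981). Estimation of the mean of a multivariate normal distribution. *Annals of Statistics* 9, 1135–1151.

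Tang, X. and P. Yu (2026). Estimation of random-coefficient dynamic panel data models with a fixed $T$. arXiv:2608.23988.

Voinov, V. G. and M. S. Nikulin (1993). *Unbiased Estimators and Their Applications*, Vol. 1. Kluwer.

# Mathematical Appendix

We use two classical inequalities (Rivlin, 1990, Chapter 2). If a real polynomial $p$ of degree at most $l$ is bounded by one on $[-1,1]$, then
$$|p^{(j)}(0)|\le l^j,\qquad |p(x)|\le \exp\big(l\sqrt{2(|x|-1)}\big)\ \text{ for }|x|\ge1. \tag{A.1}$$
They follow from V. Markov's coefficient bound and Chebyshev's growth bound. Applied to one variable at a time, the first also bounds mixed derivatives on a cube.

## A.1 Lemmas

**Lemma A.1.** *Let $\theta\mapsto\ell_\theta$ map a set into a real Hilbert space, and write $\ell_\nu=\int\ell_\theta\,d\nu$. Suppose $|\int g\,d\nu|\le a|\nu|+b\|\ell_\nu\|$ for every finitely supported signed measure $\nu$. Then there is a $\varphi$ with $\|\varphi\|\le b$ and $\sup_\theta|g(\theta)-\langle\varphi,\ell_\theta\rangle|\le a$.*

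**Proof.** The functional $(\nu,\ell_\nu)\mapsto\int g\,d\nu$ is dominated by the norm $a|\nu|+b\|\ell\|$ on the direct sum of the two spaces. Extend it by the Hahn–Banach theorem. Its restriction to the second summand is $\langle\varphi,\cdot\rangle$ with $\|\varphi\|\le b$. Its value at $(\delta_\theta,0)$ is $g(\theta)-\langle\varphi,\ell_\theta\rangle$. ∎

For the lower bounds we set $y_{i0}=0$. The unit's parameter is $\theta=(\rho,\gamma)\in\Theta$ with $\tau=\tau_1$, except in Theorem 5, where it also includes $\tau$. Let $p_\theta$ be the density of $y$ given $W$. Let $G_0$ make $\rho$ uniform on $J$, with $\gamma=0$ and $\tau=\tau_1$, and put $p_0=\int p_\theta\,dG_0$. For a set of designs $\mathcal N$ with $\Pi(\mathcal N)>0$, let
$$\mathcal H=L^2\big(p_0(y)\,dy\,\Pi(dW\mid\mathcal N)\big),\qquad E_\theta\varphi=\iint\varphi\,p_\theta\,dy\,\Pi(dW\mid\mathcal N).$$

**Lemma A.2.** *(a) Consider Gaussian densities whose mean and precision matrix, $\Sigma^{-1}$, are bounded in $W$ and depend holomorphically on some parameters. Suppose that on an open set of parameters, $2\operatorname{Re}(v'\Sigma^{-1}v)-\tau_1m(v)\ge c|v|^2$, locally uniformly in the parameters and uniformly in $W\in\mathcal N$. Then on that set the expectation of any $\varphi\in\mathcal H$ is holomorphic and locally bounded by $C\|\varphi\|$.*

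*(b) $R_n\ge cn^{-1/2}$, and for each $n$ there is a $\varphi_n\in\mathcal H$ with*
$$\|\varphi_n\|\le C\sqrt n\,R_n,\qquad \sup_\theta|E_\theta\varphi_n-g(\theta)|\le CR_n.$$

**Proof.** (a) Since $|\partial_\rho Q_\rho(y)|\le C|y|^2$, integrating over an interval of length $c/(1+|y|^2)$ at the minimizing $\rho$ gives
$$p_0(y)\ge c(1+|y|^2)^{-1}e^{-\tau_1m(y)/2}.$$
Each density $p$ in the family therefore satisfies $|p|^2/p_0\le Ce^{-c|y|^2}$, locally uniformly. The claim follows from the Cauchy–Schwarz inequality and Morera's theorem. In particular, $\ell_\theta=p_\theta/p_0\in\mathcal H$ for each admissible $\theta$.

(b) The bound $R_n\ge cn^{-1/2}$ follows by comparing the homogeneous models with $\rho=0$ and either $\gamma=0$ or $\gamma=cn^{-1/2}w$.

Next let $\nu=\nu^+-\nu^-$ have total mass zero, $|\nu|\le1$ and $\|\ell_\nu\|\le n^{-1/2}$. Draw the unit's parameter from $(1-|\nu|/2)G_0+\nu^\pm$ when $W\in\mathcal N$, and from $G_0$ otherwise. The $\chi^2$ divergence between the two resulting laws is at most $2/n$ per unit, hence at most $e^2-1$ for the sample. Le Cam's two-point bound gives $|\int g\,d\nu|\le CR_n$. By homogeneity, for every $\nu$ of total mass zero,
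$$\Big|\int g\,d\nu\Big|\le CR_n\big(|\nu|+\sqrt n\,\|\ell_\nu\|\big).$$
A general $\nu$ has total mass $\langle\ell_\nu,1\rangle$, which is at most $\|\ell_\nu\|$ in absolute value. Subtracting this multiple of $G_0$, and using $\int g\,dG_0=0$, extends the inequality to all $\nu$. Apply Lemma A.1. ∎

**Lemma A.3.** *Let $\mathcal B$ be any $2k$-dimensional subspace containing $e_T$, and put $s(y)=s_{\min}(Z)$.*

*(a) The polynomial $\Gamma$ is not identically zero.*

*(b) If $0\le r<T-2k-2$, then $\int s(y)^{-r}e^{-c|y|^2}dy\le C$, uniformly in $\mathcal B$.*

**Proof.** The eigenvalues of $H$ are $2\cos(j\pi/(T+1))$, $j=1,\dots,T$, and they are distinct.

(a) Suppose $PHy$ is a multiple of $Py$ whenever $Py\neq0$. Taking $y\in\mathcal B^\perp$ gives $PHP=bP$ for a scalar $b$. Adding any $y_1\in\mathcal B$ to $y$ shows that $PHy_1$ is parallel to every vector of $\mathcal B^\perp$. As $\dim\mathcal B^\perp\ge2$, this forces $PHy_1=0$. Hence $PH=bP$, so $H$ has a repeated eigenvalue, a contradiction.

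(b) We have $s(y)=\min_{|b|=1}|P(b_1I+b_2H)y|$. At most one singular value of $b_1I+b_2H$ is smaller than some $c>0$ that depends only on $T$. So $P(b_1I+b_2H)$ has at least $T-2k-1$ singular values no smaller than $c$. A union bound over an $\varepsilon$-net of the unit circle shows that $\{|y|\le1,\ s(y)\le\varepsilon\}$ has volume at most $C\varepsilon^{T-2k-2}$. The claim follows because $s$ is homogeneous of degree one. ∎

**Lemma A.4.** *Let $\nu$ be a signed measure on $\Theta$ with $|\nu|\le1$, and put $P_\nu(y)=\int e^{-|A_\rho y-W\gamma|^2/2}\,d\nu$. If*
$$\int_{|y|\le N^{3/5}}P_\nu(y)^2e^{m(y)/2}\,dy\le e^{-2N},$$
*then, as $N\to\infty$, uniformly in $\nu$ and in bounded $W$ of full column rank,*
$$\Big|\int g\,d\nu\Big|\le\|W^+\|\,e^{-(1-h_T)N+o(N)}.$$

**Proof.** Write $w'\gamma=\|W^+\|\,\bar w'W\gamma$ with $|\bar w|\le1$. Let $\mu$ be the marginal on $J$ of the signed measure $(\bar w'W\gamma)\,\nu$, and put
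$$\hat\mu(z)=\int\frac{\mu(d\rho)}{z-\rho}.$$
Then $|\mu|\le C$, and we must bound $\hat\mu(1)$.

Let $U$ be an orthonormal basis of $\mathcal B$. By compactness, it is enough to consider a sequence of $(N,W,\nu)$ along which $U$ converges. Call $v$ *regular* if $\Gamma(v)\ne0$ for the limiting subspace. Regular vectors are dense by Lemma A.3(a).

*Step 1: a pointwise bound.* Derivatives of $P_\nu$ of any fixed order are uniformly bounded. Fix $R$ and $\delta>0$, and let $|y|\le R\sqrt N$. Approximate $P_\nu$ by its Taylor polynomial of degree $l-1$ on the ball of radius $\varrho=e^{-\delta N}$ about $y$. On this ball $m$ varies by $o(1)$. Equivalence of norms on polynomials gives
$$|P_\nu(y)|\le C_l\big(\varrho^{-T/2}e^{-N-m(y)/4}+\varrho^l\big).$$
Since $m(y)\le CN$, the second term is negligible for large $l$. As $\delta$ is arbitrary,
$$|P_\nu(y)|\le e^{-N-m(y)/4+o(N)}\qquad\text{for }|y|\le R\sqrt N. \tag{A.2}$$

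*Step 2: removing $\gamma$.* Fix a regular $v$ and $t_1\ge1$. We claim that for $j=0,1$, uniformly in $t\in[0,t_1]$,
$$I_j(t):=\int\rho^je^{-tNQ_\rho(v)/2}\,d\mu\quad\text{satisfies}\quad |I_j(t)|\le e^{-N-tNm(v)/4+o(N)}. \tag{A.3}$$

First take $t\in[\delta,t_1]$, where $\delta>0$, and fix $\varepsilon>0$. Let $b=U'A_\rho'W\gamma$. Since $A_\rho'W\gamma\in\mathcal B$ and $A_\rho^{-1}$ is a polynomial in $\rho$,
$$W\gamma=(A_\rho')^{-1}Ub$$
is a polynomial in $(\rho,b)$. It is linear in $b$, has degree at most $T$, and has uniformly bounded coefficients. With $\Psi(y)=(y'Hy/2,\,-|Ly|^2/2,\,U'y)$,
$$-\tfrac12|A_\rho y-W\gamma|^2=-\tfrac12|y|^2+(\rho,\rho^2,b')\Psi(y)-\tfrac12|W\gamma|^2 .$$
The derivative of $\Psi$ is onto at $\sqrt t\,v$, because $PHv$ and $PL'Lv=Pv$ are linearly independent. This holds uniformly for $t\in[\delta,t_1]$ and large $N$. By the inverse function theorem, the image of any fixed small ball about $\sqrt t\,v$ contains $\Psi(\sqrt t\,v)+[-r,r]^{2k+2}$, for some $r\in(0,1]$ that does not depend on $t$ or $N$.

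Put $y^0=\sqrt{tN}\,v$ and $\tilde\nu=e^{-|A_\rho y^0-W\gamma|^2/2}\nu$. Define
$$\Lambda(x)=\int\exp\big(N\rho x_1+N\rho^2x_2+\sqrt N\,b'x_3\big)\,d\tilde\nu .$$
If $\Psi(\tilde y)=\Psi(\sqrt t\,v)+x$, then
$$\Lambda(x)=e^{N(|\tilde y|^2-t|v|^2)/2}P_\nu(\sqrt N\,\tilde y).$$
Taking the ball small enough, (A.2) gives, for large $N$,
$$|\Lambda(x)|\le M:=e^{-N-tNm(v)/4+\varepsilon N}\qquad\text{on }[-r,r]^{2k+2}.$$

On this cube the exponent in $\Lambda$ is at most $CN$ in absolute value, and $M\ge e^{-CN}$. For a large constant $K$, the Taylor polynomial of $\Lambda$ of degree $\lfloor KN\rfloor$ therefore has error at most $M$. Apply the first inequality in (A.1) to that polynomial, differentiating in $x_1$ and $x_3$. For every monomial of degree at most $KN$,
$$\Big|\int\rho^{l_0}b^{l}\,d\tilde\nu\Big|\le2M\,(K/r)^{l_0}\big(\sqrt N\,K/r\big)^{|l|}.$$
For a polynomial in $(\rho,b)$, let $\|\cdot\|_*$ be the sum of the absolute values of its coefficients, each multiplied by the weight $(K/r)^{l_0}(\sqrt NK/r)^{|l|}$. This norm is submultiplicative. The integral against $\tilde\nu$ of a polynomial of degree at most $KN$ is bounded by $2M$ times its norm.

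Now
$$I_j(t)=\int\rho^j(\bar w'W\gamma)\,e^{S}\,d\tilde\nu,\qquad S=\tfrac12|W\gamma|^2-b'U'y^0 .$$
On $\Theta$ we have $|S|\le C\sqrt N$. As polynomials, $\|S\|_*\le C_1N$ and $\|\rho^j\bar w'W\gamma\|_*\le C_1\sqrt N$, where $C_1\geq 1$ depends on $K$ and $r$.

Replace $e^S$ by its Taylor polynomial of degree $l_1=\lceil\delta_1N\rceil$. The error is at most
$$e^{C\sqrt N}(C\sqrt N)^{l_1}/l_1!\le e^{-cN\log N},$$
which is negligible relative to $M$. For small $\delta_1$ the resulting polynomial in $(\rho,b)$ has degree at most $KN$. Its integral is at most
$$2MC_1\sqrt N\sum_{l\le l_1}\frac{(C_1N)^l}{l!}\le2MC_1\sqrt N\Big(\frac{eC_1N}{l_1}\Big)^{l_1}.$$
Because $\delta_1\log(eC_1/\delta_1)\to0$ as $\delta_1\to0$, this is at most $Me^{\varepsilon N}$ for small $\delta_1$ and large $N$. Thus (A.3) holds on $[\delta,t_1]$.

Finally, on $[0,1]$ the function $I_j$ is within $e^{-2N}$ of a polynomial in $t$ of degree $O(N)$, and this degree does not depend on $\delta$. The second inequality in (A.1) extends the bound from $[\delta,1]$ to $[0,\delta]$ at the cost of a factor $e^{C\sqrt\delta N}$. Since $\delta$ is arbitrary, (A.3) follows.

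*Step 3: the transform $\hat\mu$ is small outside $\Omega$.* Let $m_0=\min_{|v|=1}m(v)>0$ and $0<\varepsilon<m_0/2$. For $z_0\notin\Omega$ there is a regular unit vector $v$ such that $2\operatorname{Re}Q_z(v)\le m(v)+\varepsilon$ for all $z$ near $z_0$. For such $z$ and all $\rho\in J$, we have $\operatorname{Re}[Q_\rho(v)-Q_z(v)]\ge m_0/4$. Also
$$Q_\rho(v)-Q_z(v)=(z-\rho)\big[v'Hv-(z+\rho)|Lv|^2\big].$$
Hence
$$\frac1{z-\rho}=\frac N2\big[v'Hv-(z+\rho)|Lv|^2\big]\int_0^\infty e^{-tN[Q_\rho(v)-Q_z(v)]/2}\,dt .$$
Integrate this against $\mu$, and take $t_1=\max(1,8/m_0)$. By (A.3), the range $t\le t_1$ contributes at most $e^{-N+\varepsilon t_1N/4+o(N)}$. The range $t>t_1$ contributes at most $CN\int_{t_1}^\infty e^{-tNm_0/8}dt\le Ce^{-N}$. Finitely many neighbourhoods cover a compact set, and $\varepsilon$ is arbitrary. So
$$|\hat\mu(z)|\le e^{-N+o(N)}$$
uniformly on compact subsets of $\mathbb C\setminus\Omega$. This proves the lemma when $1\notin\Omega$.

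*Step 4: the case $1\in\Omega$.* Fix a small $\delta>0$. The function $\log|\hat\mu|$ is subharmonic on $\{z\in\Omega:h(z)<1-\delta\}$. It is at most $-N+o(N)$ on $\partial\Omega$. It is at most a constant $C_\delta\geq 0$ on $\{h=1-\delta\}$, because this set is at a positive distance from $J$. The maximum principle gives
$$\log|\hat\mu(1)|\le\Big(1-\frac{h_T}{1-\delta}\Big)\big(-N+o(N)\big)+C_\delta .$$
Let $\delta\to0$. ∎

## A.2 Proofs of Propositions and Theorems

### A.2.1 Proof of Proposition 1

(a) The function $m$ is continuous and positive on the unit sphere. So $\Omega$ is open, and it contains $J$.

A real $z>\bar\rho$ belongs to $\Omega$ if and only if $2Q_z-Q_{\bar\rho}$ is positive definite. Sufficiency follows from $m\le Q_{\bar\rho}$. For necessity, suppose $Q_{\bar\rho}(v)\ge2Q_z(v)$ for some $v\ne0$. Convexity of $\rho\mapsto Q_\rho(v)$ then gives $m(v)=Q_{\bar\rho}(v)$, so $z\notin\Omega$.

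This condition says that $\|A_{\bar\rho}A_z^{-1}\|^2<2$. The entries of
$$A_{\bar\rho}A_z^{-1}=I+(z-\bar\rho)\sum_{j\ge1}z^{j-1}L^j$$
are nonnegative and nondecreasing in $z$, so the norm increases to infinity. By the symmetry $v_t\mapsto(-1)^tv_t$, the set $\Omega\cap\mathbb R$ is a bounded interval.

Since $\operatorname{Re}Q_{a+ib}(v)=Q_a(v)-b^2|Lv|^2$, the vertical sections of $\Omega$ are uniformly bounded intervals centred on the real axis. Thus $\Omega$ is bounded and simply connected. No boundary component of $\Omega\setminus J$ is a single point, so its Dirichlet problem has a unique solution (Ransford, 1995, Section 4.2).

(b) By (2.2), the matrix of $(2Q_1-Q_{\bar\rho})/(1+\bar\kappa)$ is tridiagonal. Its off-diagonal entries are $-1$ and its last diagonal entry is $1/(1+\bar\kappa)$. The other diagonal entries are $2-\bar\kappa^2/(1+\bar\kappa)=2\cos\lambda$.

The leading minors of order $j<T$ are $\sin((j+1)\lambda)/\sin\lambda$. They are all positive if and only if $T\lambda<\pi$. The determinant has the sign of
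$$\sin T\lambda-(1+\bar\kappa)\sin(T-1)\lambda=\sqrt2\,\bar\kappa\,\sin\big((T_0-T)\lambda\big).$$
This identity follows from $(1+\bar\kappa)\cos\lambda=1+\bar\kappa-\bar\kappa^2/2$ and $\cos(T_0\lambda)=(1-\bar\kappa/2)/\sqrt2$. Hence the matrix is positive definite if and only if $T<T_0$. ∎

### A.2.2 Proof of Proposition 2

For $f\in\mathcal B^\perp$ we have $(A_\rho f)'u=(1+\rho^2)f'y-\rho f'Hy$. The fields $f_1$ and $f_2$ lie in $\mathcal B^\perp$ and satisfy $Z'(f_1,f_2)=\Gamma I_2$. By (2.3), for any polynomial $p$ and given $(\rho,\gamma,W)$,
$$E\operatorname{div}(pf_1)=\tau(1+\rho^2)E(p\Gamma),\qquad E\operatorname{div}(pf_2)=-\tau\rho E(p\Gamma).$$
Apply the first identity once and the second twice. The conditional means of $\pi_1$ and $\pi_2$ are then $\tau(1+\rho^2)$ and $\tau^2\rho^2$ times that of $\pi_0$. Hence $\varsigma_i$ has conditional mean zero.

It also follows that the roots of $\mu_0t^2-\mu_1t+\mu_2$ are $\tau$ and $\tau E(\rho_i^2\Gamma_i^3)/\mu_0\le\tau\bar\rho^2$. The conditional density of $y$ is bounded below on the unit ball. So Lemma A.3(a) and compactness of the set of subspaces give $\mu_0\ge c$. The larger root is therefore a smooth function of the three means near $(\mu_0,\mu_1,\mu_2)$, uniformly over $\mathcal P$. The $\pi_j$ have uniformly bounded moments of all orders. Rosenthal's inequality and a Taylor expansion complete the proof. ∎

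### A.2.3 Proof of Theorem 1

*Lower bound.* If $h_T=0$, use $R_n\ge cn^{-1/2}$. Otherwise take $\varphi_n$ from Lemma A.2, with $\mathcal N$ the set of all designs, and put
$$F(z)=(1-z)E_{z,Bw}\varphi_n-B .$$
This function is holomorphic on $\Omega$, and $F(1)=-B$. We have $|F|\le CR_n$ on $J$. On the compact set $\{h\ge\delta\}\subset\Omega$ we have $|F|\le C_\delta\sqrt nR_n$. Put $h_\delta=(h_T-\delta)/(1-\delta)$. The maximum principle for $\log|F|$ gives
$$B\le C_\delta R_n^{h_\delta}(\sqrt nR_n)^{1-h_\delta},$$
so $R_n\ge c_\delta n^{-(1-h_\delta)/2}$. Let $\delta\to0$.

*Upper bound.* Let $V_n(W,t)$ be the minimum in (3.2). Rescale $y$ and $\gamma$ by $\sqrt t$ and apply Lemma A.4, with $B$ enlarged and $N=\frac12\log n$. By homogeneity, every $\nu$ satisfies
$$\Big|\int g\,d\nu\Big|\le\epsilon_n\big(|\nu|+\sqrt n\,\|\ell_\nu\|\big),\qquad \epsilon_n=\|W^+\|\,n^{-(1-h_T)/2+o(1)}.$$
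Here $\ell_\theta=p_\theta e^{tm/2}$, and the norm is that of $L^2(e^{-tm/2}dy)$ on the ball $|y|\le(\log n)^{2/3}$. Lemma A.1 then gives $V_n(W,t)\le2\epsilon_n^2$, uniformly for $t\in[\tau_1/2,2\tau_2]$.

Fix a small $\delta>0$. By Proposition 2, the event $|\hat\tau-\tau|>n^{-1/2+\delta}$ has probability $O(n^{-1})$. It contributes $O(n^{-1})$ to the mean squared error because the estimator is truncated. Off this event, on the ball,
$$p_{\rho,\gamma,\tau}\le n^{o(1)}e^{-\hat\tau m/2},\qquad |p_{\rho,\gamma,\tau}-p_{\rho,\gamma,\hat\tau}|\le n^{-1/2+\delta+o(1)}e^{-\hat\tau m/2}.$$
Condition on $\hat\tau$, $W_i$ and the unit's coefficients. The second moment of $\varphi_{W_i,\hat\tau}(y_i)$ is at most $n^{1+o(1)}V_n$. By the Cauchy–Schwarz inequality, its bias is at most $n^{\delta+o(1)}V_n^{1/2}$. Averaging over units, the mean squared error is at most
$$n^{-(1-h_T)+2\delta+o(1)}E\|W_i^+\|^2 .$$
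Assumption 3 applies, and $\delta$ is arbitrary. ∎

### A.2.4 Proof of Theorem 2

*Moments.* Let $f_0\in\mathcal B$ solve the first two sets of equations in (4.1), so that $|f_0|\le C/d$. Where $s(y)>0$,
$$f=f_0+Z(Z'Z)^{-1}\big(-f_0'L'Ly,\ \ v'y-f_0'Hy\big)'.$$
Hence $|f|\le C|y|/(sd)$ and $|\operatorname{div}f|\le C|y|/(s^2d)$. Also $|a_0|+|a_1|\le C|y|/d$.

Suppose $\xi\eta<-|\xi|$. Then either $\xi>0$ and $\chi(\eta)=1$, or $\xi<0$ and $\chi(\eta)=0$. In both cases the ratio in $\psi$ is, up to sign, the bounded Mills ratio at $|\xi|/\sigma$. Its derivatives grow at most polynomially. Therefore
$$|\hat\theta_i(\tau)|\le Cd^{-2}(1+|y|)^C(1+s^{-2})\Big[1+\mathbf 1\{\xi\eta\ge-|\xi|\}\,e^{\tau\xi^2/2}\Big]. \tag{A.4}$$

Write $y=y^\circ+\xi v$, so that $(Dv)'Dy^\circ=0$ and $v'y^\circ=\eta$. Since $v_T=0$, identity (2.2) gives
$$|A_\rho y|^2=|A_\rho y^\circ|^2+2\kappa^2\xi\eta+(\rho+\kappa^2\omega)\xi^2 .$$
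The function $\rho+(1-\rho)^2\omega$ is convex. It equals $1$ at $\rho=1$ and $q(W)>1$ at $\rho=\bar\rho$. It is therefore at least $q_0$ on $J$. On the set $\{\xi\eta\ge-|\xi|\}$, the density of $y$ is thus at most
$$C\exp\big(-c|y^\circ|^2-\tau q_0\xi^2/2+C|y|\big).$$
For $p<q_0$, the density times the $p$th power of the square bracket in (A.4) is bounded by $Ce^{-c|y|^2}$ everywhere. Since $2p<5\le T-2k-2$, Lemma A.3(b) gives the moment bound.

These bounds also justify (2.3) for the fields $\psi v$ and $\psi f$. For the latter, insert a cutoff in $s(y)/\varepsilon$, noting that $s$ is Lipschitz. The resulting error is at most a constant times $\int_{s\le2\varepsilon}s^{-2}e^{-c|y|^2}dy$, which tends to zero.

*Unbiasedness.* Along the direction $v$ we have $\partial_v\xi=1$ and $\partial_v\eta=\partial_va_0=0$. Hence $\partial_v\psi=a_0+\tau\xi\psi$. By (2.2) and $W'Dv=0$,
$$(A_\rho v)'u=\xi+\kappa\big[\kappa v'y-(Lv)'W\gamma-\xi\big].$$
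Applying (2.3) to $\psi v$ yields
$$E(a_0)/\kappa=\tau E\big\{\psi\,[\kappa v'y-(Lv)'W\gamma-\xi]\big\}. \tag{A.5}$$
Next, $A_\rho'A_\rho=I-\rho H+\rho^2L'L$ and (4.1) give
$$(A_\rho f)'u=f'y-\rho v'y-(Lv)'W\gamma=\kappa v'y-(Lv)'W\gamma-(v-f)'y .$$
Applying (2.3) to $\psi f$ shows that the right side of (A.5) equals $E[\hat\theta_i(\tau)-a_1]$. Finally, $E(a_0)+\kappa E(a_1)=w'W^+E(A_\rho y)=w'\gamma$. Therefore $E\hat\theta_i(\tau)=w'\gamma/\kappa$. ∎

### A.2.5 Proof of Theorem 3

Choose $p\in(2,\min(q_0,5/2))$ and $\varepsilon>0$ with $p(1+\varepsilon)<q_0$. For $|t-\tau|\le\varepsilon\tau$, the bound (A.4) holds for $\hat\theta_i(t)$ and its first two derivatives in $t$, with $(1+\varepsilon)\tau$ in the exponent. These functions thus have a common envelope. Its $p$th moment is bounded uniformly over $\mathcal P$, because $E[d^{-5}]<\infty$.

Let $\Delta=E[\partial_\tau\hat\theta_i(\tau)]$. A Taylor expansion and Proposition 2 give
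$$\sqrt n(\hat\theta_{MG}-\theta_0)=n^{-1/2}\sum_i\zeta_i+o_p(1),\qquad \zeta_i=\hat\theta_i(\tau)-\theta_0+\Delta\varsigma_i .$$
The $\zeta_i$ have mean zero by Theorem 2, and they have uniformly bounded $p$th moments.

The conditional mean of $\zeta_i$ is $w'\gamma/\kappa-\theta_0$ for every real $\gamma$, since Theorem 2 holds for any $B$. Differentiating it in the direction $w$ gives
$$1/\kappa=\tau E[\zeta_i\,w'W'u\mid\rho,\gamma,W].$$
By the Cauchy–Schwarz inequality, $E\zeta_i^2\ge c$. Lyapunov's theorem therefore applies uniformly. The envelope and the law of large numbers give $\hat s^2-E\zeta_i^2\to_p0$ uniformly.

For the bound on $R_n$, truncate $\hat\theta_{MG}$ to $[-B/\bar\kappa,B/\bar\kappa]$. The event $|\hat\tau-\tau|>\varepsilon\tau$ has probability $O(n^{-1})$. Off this event, replacing $\tau$ by $\hat\tau$ changes the estimator by at most $|\hat\tau-\tau|$ times the sample mean of the envelope. By Hölder's inequality and Proposition 2, this product has mean square $O(n^{-1})$. The lower bound is in Lemma A.2(b). ∎

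### A.2.6 Proof of Theorem 4

Choose $W_*$ of full column rank in the support of $\Pi$, with $q(W_*)<(1+\bar\rho)^2/2$. Put $\Xi=(W_*'W_*)^{-1}$ and $P_*=W_*\Xi W_*'$.

Let $z\in[\bar\rho,1]$, and let $v\ne0$ satisfy $P_*A_zv=0$. Functions of $L$ commute, so
$$A_{\bar\rho}v=(DA_z^{-1})(A_{\bar\rho}D^{-1})A_zv .$$
For $e$ orthogonal to the columns of $W_*$, identity (2.2) gives $|A_{\bar\rho}D^{-1}e|^2\le q(W_*)|e|^2$. The norm of the Toeplitz matrix $DA_z^{-1}$ is at most the supremum of its symbol on the unit circle, which is $2/(1+z)$. Thus $Q_{\bar\rho}(v)<2Q_z(v)$. By compactness there is an $s_0\in(0,1)$ such that
$$2v'A_z'(I-s_0P_*)^{-1}A_zv>Q_{\bar\rho}(v)\ge m(v)\qquad\text{for all }v\ne0,\ z\in[\bar\rho,1].$$
At $z=\bar\rho$ the same inequality holds with any $s\in[0,s_0]$ in place of $s_0$.

Now fix $\gamma=Bw$, and consider the Gaussian laws defined by
$$A_zy\sim N\big(W\gamma,\ \tau_1^{-1}(I-sW\Xi W')\big).$$
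Take $\mathcal N$ to be a small neighbourhood of $W_*$. Then the condition of Lemma A.2(a) holds on a connected neighbourhood of the path in $(z,s)$ that runs from $(\bar\rho,0)$ to $(\bar\rho,s_0)$ and then to $(1,s_0)$.

Suppose $\sqrt nR_n$ is bounded along a subsequence. The functions $\varphi_n$ of Lemma A.2(b) then have a weak limit point $\varphi\in\mathcal H$, which satisfies $E_\theta\varphi=g(\theta)$ on $\Theta$. For $\rho\in J$ this expectation is entire in $\gamma$, so the equality holds for all real $\gamma$.

Let $F(z,s)$ be the expectation of $\varphi$ under the laws above. For $z\in J$ and small $s<0$, these laws are obtained by adding $N(0,-s\tau_1^{-1}\Xi)$ noise to $\gamma$. Fubini's theorem applies by Lemma A.2(a), and it gives $(1-z)F(z,s)=B$. By analytic continuation this identity holds along the whole path. At $z=1$ it gives $B=0$, a contradiction. ∎

### A.2.7 Proof of Corollary 1

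On $\{v_T=0\}$, the form $|Dv|^2$ has eigenvalues $4\sin^2(j\pi/2T)$ with eigenvectors $(\sin(j\pi t/T))_t$, for $j=1,\dots,T-1$. The regressors impose $k-1$ further linear constraints. By the Courant–Fischer theorem,
$$\omega(W)\ge\frac1{4\sin^2(k\pi/2T)}. \tag{A.6}$$
Equality holds when the columns of $W$ are proportional to $(\cos(j\pi(t-\frac12)/T))_t$, for $j=0,\dots,k-1$.

(a) If $T>k\pi/\lambda$, then (A.6) and (3.1) give $q(W)\ge q_0>2$ for all $W$. The simpler sufficient condition follows from $\lambda\ge\bar\kappa/\sqrt{1+\bar\kappa}\ge\bar\kappa/(1+\bar\kappa/2)$.

It remains to verify $E[d^{-5}]<\infty$, which is immediate when $k=1$. Otherwise let $x_2,\dots,x_k$ be the columns of $X$. For a unit vector $(b_1',b_2')'$,
$$Wb_1+L'Wb_2=b_{11}\iota+b_{21}L'\iota+\sum_{j\ge2}(b_{1j}I+b_{2j}L')x_j .$$
If all the coefficients with $j\ge2$ are small, this vector is bounded away from zero. If not, one of the matrices $b_{1j}I+b_{2j}L'$ has $T-1$ singular values bounded below. Indeed, the Gram matrix of its first $T-1$ rows has eigenvalues $b_{1j}^2+b_{2j}^2+2b_{1j}b_{2j}\cos(l\pi/T)$, for $l=1,\dots,T-1$.

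Since $X$ has a bounded density and bounded support, the vector has norm at most $C\varepsilon$ with probability $O(\varepsilon^{T-1})$. A union bound over an $\varepsilon$-net of the sphere in $\mathbb R^{2k}$ gives $\Pr(d\le\varepsilon)=O(\varepsilon^{T-2k})$. As $T-2k\ge7$, the moment is finite.

(b) The inequality on $T$ gives $k\pi/2T\ge\bar\kappa/(1+\bar\rho)$. Since $\tan x>x$, it follows that
$$\sin^2(k\pi/2T)>\frac{\bar\kappa^2}{2(1+\bar\rho^2)}.$$
A design attaining equality in (A.6) thus has $q<(1+\bar\rho)^2/2$. After its regressors are scaled down, such a design lies in the support of $\Pi$. The function $q$ is continuous at designs of full column rank, so Theorem 4 applies. ∎

### A.2.8 Proof of Theorem 5

Take $\varphi_n$ from Lemma A.2, with $\tau$ included in the unit's parameter and $\mathcal N$ the set of all designs. Put
$$F(z,t)=(1-z)E_{z,Bw,t}\,\varphi_n-B .$$
This function is holomorphic, and locally bounded by $C\sqrt nR_n$, wherever $2\operatorname{Re}[tQ_z(v)]>\tau_1m(v)$ for all $v\ne0$. That region contains $J\times\{\operatorname{Re}t>\tau_1/2\}$. For a large enough $\tau_*>\tau_2$, it also contains $[-1,1]\times\{\tau_*\}$. On $J\times[\tau_1,\tau_2]$ we have $|F|\le CR_n$.

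For each $z\in J$, apply the maximum principle to $\log|F|$ in $t$, on a fixed thin rectangle around $[\tau_1,\tau_*]$ with $[\tau_1,\tau_2]$ removed. This gives
$$|F(z,\tau_*)|\le CR_n\,n^{(1-h_1)/2},$$
where $h_1>0$ is the harmonic measure of $[\tau_1,\tau_2]$ at $\tau_*$. Apply it again in $z$, on a thin rectangle around $[-1,1]$ with $J$ removed. With $h_2>0$ the harmonic measure of $J$ at $1$,
$$B=|F(1,\tau_*)|\le CR_n\,n^{(1-h_1h_2)/2}.$$
The theorem follows with $\delta=h_1h_2/2$. ∎
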